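\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{outtheorem}{Theorem}
\renewcommand{\theouttheorem}{\Alph{outtheorem}}
\newtheorem{outcorollary}[outtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}
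\DeclareMathOperator{\tr}{Tr}

\numberwithin{equation}{section}

\title{Long-time behavior of Ricci flows with semisimple symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inhomogeneous version of the Dynamical Alekseevskii Conjecture for semisimple groups. A Ricci flow with a cocompact semisimple group of isometries becomes singular in finite time as soon as one orbit is not covered by a Euclidean space. If the flow is immortal, then it splits off a symmetric space asymptotically, uniformly on the whole manifold and at the rate $t^{-1/2}$. There is no assumption on the cohomogeneity, on the orbit types or on the decay of the curvature, and the results apply to local symmetries of closed manifolds. They follow from a new monotone quantity, which couples the Killing fields to a harmonic map heat flow of Cartan decompositions.
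\end{abstract}

\maketitle

\section{Introduction}\label{section:1}

A family of Riemannian metrics $g(t)$ on a connected manifold $M$ is a Ricci flow if
\[
\frac{\partial g(t)}{\partial t}=-2\ric(g(t)),\qquad g(0)=g_0 .
\]
This equation goes back to Hamilton \cite{ham82}. If $g_0$ is complete with bounded curvature, then by Shi \cite{shi} and Chen--Zhu \cite{chenzhu} there is a unique maximal complete solution $g(t)$, $t\in[0,T)$, whose curvature is bounded on compact time intervals. It inherits all isometries of $g_0$. We call it \textit{immortal} if $T=\infty$. If $T<\infty$, the curvature becomes unbounded as $t\to T$.

Einstein metrics of negative scalar curvature are the simplest immortal solutions, and their symmetries are very restricted. B\"ohm and Lafuente \cite{bl23} proved the Alekseevskii Conjecture, according to which the homogeneous ones are diffeomorphic to $\R^n$. Their method needs only a cocompact action. In \cite{bl25} they showed that a negative Einstein manifold with a proper cocompact isometric action of a connected unimodular group is the product of a symmetric space and a compact Einstein manifold.

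The \textit{Dynamical Alekseevskii Conjecture}, which originates in \cite{bl18}, asks for the same topological conclusion under the Ricci flow: an immortal homogeneous solution should be covered by $\R^n$. B\"ohm \cite{boe} settled the compact case. Araujo treated groups with a compact semisimple normal subgroup \cite{ara1} and a further family of non-compact spaces \cite{ara3}, and Billon \cite{bil} treated dimension five. For a semisimple group $G$, Araujo \cite{ara2} proved the conjecture for Nikonorov's \textit{awesome} metrics \cite{nik}, that is, for the homogeneous metrics which make the two summands of a Cartan decomposition $\fg=\fk\oplus\fp$ orthogonal. He also found their blow-up and blow-down limits. That paper is our starting point.

All these results concern an ordinary differential equation. When the action is only cocompact, the Ricci flow is a system of partial differential equations, and the curvature estimates of \cite{boe} are no longer available. Its long-time behavior has been studied mainly for abelian and nilpotent symmetry groups, see \cite{lot10,gs,wood}. Here we deal with semisimple groups, in the following generality.

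We say that $(M,g_0,G)$ is \textit{admissible} if $G$ is a connected semisimple Lie subgroup of the isometry group $I(M,g_0)$ whose normalizer in $I(M,g_0)$ acts cocompactly on $M$. For instance, $G$ itself may act cocompactly. Singular orbits, compact factors and an infinite center are all allowed.

\begin{outtheorem}\label{thm:A}
Let $(M,g_0,G)$ be admissible. If the universal cover of some $G$-orbit is not diffeomorphic to a Euclidean space, then the Ricci flow starting at $g_0$ becomes singular in finite time.
\end{outtheorem}

For a transitive action and an awesome metric this is \cite[Theorem A]{ara2}. The point of Theorem \ref{thm:A} is that it holds in every cohomogeneity. It applies, for example, to every $SL(n,\R)$-invariant metric on $SL(n,\R)\times N$, where $n\geq3$ and $N$ is any closed manifold. Such metrics depend on arbitrary functions on $N$, and by \cite{dl} some of them have negative Ricci curvature when $N$ is hyperbolic. We also obtain an explicit bound for the singular time which involves no derivatives of $g_0$ (Theorem \ref{thm:monotone}).

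The obstacle in the proof is that $\fg$ carries no invariant inner product when $G$ is non-compact. The size of the Killing fields is therefore not a function on the orbit space, and one cannot apply the maximum principle to it. An awesome metric comes with a preferred Cartan decomposition, which supplies an inner product. In general we let the Cartan decomposition depend on the point and on time. It is then an equivariant map
\[
u_t\colon M\to\Sigma=G/K
\]
to the symmetric space of $\fg$, endowed with the metric given by the Killing form $B$, and we evolve $u_t$ by the harmonic map heat flow. Both the differential $\omega=du_t$ and the collection $\mu$ of all Killing fields can be viewed as $\fg$-valued $1$-forms. On the symmetric solution $(\Sigma,(t+1)B)$ they satisfy $\mu=(t+1)\omega$. Our main estimate (Proposition \ref{prop:main}) is a differential inequality for
\[
V=|\mu-(t+1)\omega|^2
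\]
in which the curvature of $M$ does not appear.

The map $u_t$ is a submersion, and $G$ permutes its fibers transitively. Let $F_t$ be the fiber over the point fixed by $K$. The next two results say that, after rescaling, all the geometry not accounted for by $\Sigma$ lies in $F_t$. They extend \cite[Theorems B and C]{ara2} to the inhomogeneous setting.

\begin{outtheorem}\label{thm:B}
Let $(M,g_0,G)$ be admissible and suppose that $T<\infty$. Let $\lambda_j\to\infty$, and suppose that the flows $\lambda_j\,g(T+s/\lambda_j)$, based at points $x_j\in M$, converge smoothly on $s\in(-\infty,0)$ to the self-similar flow, with singular time $0$, of a complete gradient shrinking soliton. Then this soliton is a Riemannian product
\[
E_\infty\times\E^{\dim\fp}.
\]
The factor $E_\infty$ is a gradient shrinking soliton, and it is a subsequential pointed limit of the fibers $(F_{t_j},\lambda_j\,g(t_j))$, where $t_j=T-1/\lambda_j$.
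\end{outtheorem}

\begin{outtheorem}\label{thm:C}
Let $(M,g_0,G)$ be admissible and suppose that the Ricci flow $g(t)$ is immortal. Then $\fg$ has no compact factor, and $[K,K]$ acts trivially on $F_t$. Moreover, there are diffeomorphisms $\Phi_t\colon\Sigma\times F_t\to M$ and a constant $C$ such that, for all $t\geq1$ and on all of $\Sigma\times F_t$,
\[
\Big(1-\frac{C}{\sqrt t}\Big)\big(tB\oplus g(t)|_{F_t}\big)\ \leq\ \Phi_t^*g(t)\ \leq\ \Big(1+\frac{C}{\sqrt t}\Big)\big(tB\oplus g(t)|_{F_t}\big).
\]
In particular, every pointed Gromov--Hausdorff limit of $(M,t^{-1}g(t))$ as $t\to\infty$ has $(\Sigma,B)$ as a metric factor.
\end{outtheorem}

Theorem \ref{thm:C} is a dynamical counterpart, for semisimple groups, of the splitting theorem in \cite{bl25}. It assumes no Type III bound, no diameter bound and no non-collapsing. Passing to universal covers, we get a statement on arbitrary closed manifolds.

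\begin{outcorollary}\label{cor:D}
Let $g(t)$ be an immortal Ricci flow on a closed manifold $N$, and let $\fg$ be a semisimple ideal in the Lie algebra of Killing fields of the universal cover $(\tilde N,g(0))$. Then all orbits of $\fg$ are covered by Euclidean spaces, and the conclusions of Theorem \ref{thm:C} hold on $\tilde N$.
\end{outcorollary}

Equivariant harmonic maps to $G/K$ are a classical tool \cite{es,cor}. Frankel \cite{fra} and Farb--Weinberger \cite{fw} used them to find locally symmetric factors of closed manifolds, and the coupling of the harmonic map heat flow to the Ricci flow appears in \cite{ham95}. The function $V$ was suggested by the pinching estimates of \cite{ara2}, see Remark \ref{rem:awesome}. Our argument needs the semisimple group to be normalized by a cocompact group. It does not cover Levi factors acting non-trivially on the radical, and we make no claim about that case.

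The article is organized as follows. In Section \ref{section:2} we construct the maps $u_t$ and compute the evolution of $V$. Section \ref{section:3} contains the pointwise algebraic estimates. In Section \ref{section:4} we turn them into a monotone quantity and prove Theorem \ref{thm:A}. The remaining results are proved in Section \ref{section:5}.

\section{Ricci flow with a moving Cartan decomposition}\label{section:2}

Throughout the paper $(M^n,g_0,G)$ is admissible and $\hat G$ denotes the normalizer of $G$ in $I(M,g_0)$. It is a closed subgroup, so it acts properly. As $M/\hat G$ is compact, $g_0$ is complete with bounded geometry, the Ricci flow $g(t)$, $t\in[0,T)$, is $\hat G$-invariant, and continuous $\hat G$-invariant functions on $M$ attain their maximum. We write
\[
\Box\coloneqq\Delta_{g(t)}-\partial_t .
\]
Each $X\in\fg$ generates a vector field $X^*(x)=\frac{d}{dr}\big|_{r=0}\exp(rX)\cdot x$, and $[X^*,Y^*]=-[X,Y]^*$. Since $X^*$ is a Killing field at all times, Bochner's formula $\Delta|X^*|^2=2|\nabla X^*|^2-2\ric(X^*,X^*)$ gives
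\begin{equation}\label{eq:killing}
\Box|X^*|^2=2|\nabla X^*|^2 .
\end{equation}

We recall some structure theory from \cite[Chapters IV--VI]{hel}. Let $\Sigma$ be the set of Cartan decompositions of $\fg$. For $y\in\Sigma$ we write the decomposition as $\fg=\fk_y\oplus\fp_y$ and put
\[
Q_y\coloneqq-B|_{\fk_y\times\fk_y}+B|_{\fp_y\times\fp_y}.
\]
This is an inner product for which $\ad(\fk_y)$ is skew-symmetric and $\ad(\fp_y)$ is symmetric. The group $G$ acts transitively on $\Sigma$. We fix $o\in\Sigma$. Its stabilizer $K$ is the connected subgroup with Lie algebra $\fk_o$, and $(Y,k)\mapsto\exp(Y)k$ is a diffeomorphism $\fp_o\times K\to G$.

The action identifies $T_y\Sigma$ with $\fp_y$. With the metric $B$, the space $\Sigma$ is a symmetric space of non-compact type, or a point, and $\Aut(\fg)$ acts on it by isometries. Its geodesics through $y$ are the curves $\exp(r\xi)\cdot y$, $\xi\in\fp_y$, and its curvature is given by $R(\xi,\eta,\eta,\xi)=-|[\xi,\eta]|^2$. Let $d\coloneqq\dim\Sigma$. If $\xi_1,\dots,\xi_d$ is an orthonormal basis of $\fp_y$, then
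\begin{equation}\label{eq:half}
\sum_a|[\xi_a,\xi]|^2=\tfrac12|\xi|^2\qquad\text{for all }\xi\in\fp_y ,
\end{equation}
because $\ad\xi$ is symmetric, interchanges $\fk_y$ and $\fp_y$, and has squared norm $B(\xi,\xi)$.

\begin{lemma}\label{lem:flow}
There is a smooth family of $\hat G$-equivariant maps $u_t\colon M\to\Sigma$, $t\in[0,T)$, solving the harmonic map heat flow $\partial_tu=\tr_{g(t)}\nabla du$. The function $\max_M|du_t|^2$ is non-increasing.
\end{lemma}

\begin{proof}
Since the action is proper, the $\hat G$-vector bundle $M\times\fg$ has a smooth invariant fiber metric. This is an equivariant map from $M$ to the Hadamard manifold of inner products on $\fg$. The map $y\mapsto Q_y$ embeds $\Sigma$ in that manifold as a complete, totally geodesic, $\Aut(\fg)$-invariant submanifold. Composing with the nearest point projection we obtain a smooth equivariant map $u_0$.

Now we follow Eells and Sampson \cite{es}. Writing $u=\exp_{u_0}Y$ turns the heat flow into a parabolic system for a section $Y$ of $u_0^*T\Sigma$. By cocompactness its coefficients are uniformly controlled, so it has a unique short-time solution in the uniform H\"older spaces. Uniqueness implies equivariance. In the Bochner formula the Ricci curvature of $M$ cancels against the time derivative of the metric, leaving
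\begin{equation}\label{eq:bochner}
\Box|du|^2=2|\nabla du|^2+2\sum_{i,j}\big|[du(e_i),du(e_j)]\big|^2 ,
\end{equation}
where $\{e_i\}$ is a $g(t)$-orthonormal basis. Hence the maximum of the invariant function $|du|^2$ does not increase. Interior estimates then bound all derivatives of $u$ on compact subintervals of $[0,T)$, so the solution exists on $[0,T)$.
\end{proof}

For the moment let $g$ be any $G$-invariant metric and $u\colon M\to\Sigma$ any smooth $G$-equivariant map. When working at a point $x\in M$, we abbreviate $\fk_{u(x)}$, $\fp_{u(x)}$ and $Q_{u(x)}$ to $\fk$, $\fp$ and $Q$, and we measure elements of $\fg$ with $Q$. Superscripts $\fk$ and $\fp$ denote components. We define two $\fg$-valued $1$-forms $\omega,\mu$ and two $\fg$-valued $2$-forms $Z,A$ by
\begin{gather*}
\omega\coloneqq du,\qquad Q(\mu(v),X)\coloneqq g(X^*,v),\qquad Q(Z(v,w),X)\coloneqq g(\nabla_vX^*,w),\\
A(v,w)\coloneqq Z(v,w)+[\omega(v),\mu(w)]-[\omega(w),\mu(v)].
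\end{gather*}
We write $\omega_i=\omega(e_i)$, $A_{ij}=A(e_i,e_j)$ and so on. Norms are sums over all ordered indices, for instance $|A|^2=\sum_{i,j}|A_{ij}|^2$. By $\nabla\omega$ we mean the second fundamental form $\nabla du$, a symmetric $\fp$-valued tensor.

Equivariance says that $du$ maps $X^*$ to the Killing field of $X$ on $\Sigma$. Thus
\begin{equation}\label{eq:equiv}
\omega(X^*)=X^{\fp}\quad\text{for all }X\in\fg,\qquad\text{that is,}\qquad\sum_i\omega_i\otimes\mu_i=\sum_a\xi_a\otimes\xi_a .
\end{equation}
If $X\in\fk$, its Killing field on $\Sigma$ has covariant derivative $\ad X|_{\fp}$ at $u(x)$. Differentiating the equivariance relation therefore gives, at $x$,
\begin{equation}\label{eq:equiv2}
\nabla\omega(v,X^*)=[X,\omega(v)]-\omega(\nabla_vX^*)\qquad\text{for all }X\in\fk,\ v\in T_xM .
\end{equation}

The isotropy algebra $\fg_x$ is contained in $\fk$, and $[\fk,\fk]$ is semisimple. Hence $[\fk,\fk]\subset\fg_x$ holds if and only if $\dim[\fg_x,\fg_x]=\dim[\fk_o,\fk_o]$. In particular, the following notion does not depend on $u$.

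\begin{definition}
The action of $G$ is \textit{toral} if $[\fk_{u(x)},\fk_{u(x)}]\subset\fg_x$ for every $x\in M$.
\end{definition}

\begin{lemma}\label{lem:fibers}
The map $u$ is a submersion, the fiber $F=u^{-1}(o)$ is connected, and
\[
\Phi\colon\Sigma\times F\to M,\qquad\Phi(\exp(Y)\cdot o,x)=\exp(Y)\cdot x,\quad Y\in\fp_o,
\]
is a diffeomorphism. If the action is toral, then the universal cover of each orbit is diffeomorphic to a Euclidean space. Otherwise the points $x$ with $[\fk_{u(x)},\fk_{u(x)}]\not\subset\fg_x$ are dense in $M$.
\end{lemma}

\begin{proof}
By \eqref{eq:equiv}, $u$ is a submersion. The smooth inverse of $\Phi$ sends $z$ to $(u(z),\exp(-Y)\cdot z)$, where $u(z)=\exp(Y)\cdot o$. Since $M$ is connected, so is $F$.

Every orbit contains a point $x\in F$. Then $G_x\subset K$, and $G/G_x$ is diffeomorphic to $\fp_o\times K/G_x$. In the toral case $G_x$ contains $[K,K]$, so $K/G_x$ is a connected abelian Lie group, which is covered by a Euclidean space.

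The set of points $x$ with $[\fk_{u(x)},\fk_{u(x)}]\subset\fg_x$ is $G$-invariant. It therefore equals $\Phi(\Sigma\times F_0)$, where $F_0\subset F$ is the common zero set of the Killing fields of $F$ generated by $[\fk_o,\fk_o]$. As $F$ is connected, $F_0$ is either all of $F$ or nowhere dense.
\end{proof}

We now return to $g(t)$ and $u_t$, and define the $\hat G$-invariant function
\[
V\coloneqq|\mu-\tau\omega|^2,\qquad\tau\coloneqq t+1 .
\]

\begin{lemma}\label{lem:evolution}
Along the coupled flow we have $\Box|\mu|^2=2|A|^2-2d$ and
\begin{equation}\label{eq:evolution}
\tfrac12\Box V=|A|^2+\tau^2|\nabla\omega|^2+\tau^2\sum_{i,j}|[\omega_i,\omega_j]|^2-\tau|\omega|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in M$ and $y\in\Sigma$ let $\phi(x,y,t)\coloneqq\sum_k|E_k^*(x)|^2_{g(t)}$, where $\{E_k\}$ is a $Q_y$-orthonormal basis of $\fg$. Then $|\mu|^2=\phi(x,u_t(x),t)$. Since $u$ solves the heat flow, the chain rule gives
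\[
\Box|\mu|^2=\Box_x\phi+2\sum_i(d_xd_y\phi)(e_i,\omega_i)+\sum_i(\Hess_y\phi)(\omega_i,\omega_i).
\]
By \eqref{eq:killing} the first term is $2|Z|^2$. Along the geodesic $\exp(r\xi)\cdot y$ the basis $e^{r\ad\xi}E_k$ stays orthonormal. As $\ad\xi$ is symmetric, we find
\begin{gather*}
d_y\phi(\xi)=2\sum_kg([\xi,E_k]^*,E_k^*),\qquad(\Hess_y\phi)(\xi,\xi)=4\sum_k|[\xi,E_k]^*|^2,\\
(d_xd_y\phi)(v,\xi)=4\sum_kg([\xi,E_k]^*,\nabla_vE_k^*).
\end{gather*}
Put $S_{ij}\coloneqq[\omega_i,\mu_j]$, so that $Q(S_{ij},X)=g([\omega_i,X]^*,e_j)$ and $A_{ij}=Z_{ij}+S_{ij}-S_{ji}$. Using that $Z$ is skew-symmetric we get
\[
\Box|\mu|^2=2|Z|^2+8\langle Z,S\rangle+4|S|^2=2|A|^2+4\sum_{i,j}Q(S_{ij},S_{ji}).
\]
By \eqref{eq:equiv}, applied once in $i$ and once in $j$, and by \eqref{eq:half},
\[
\sum_{i,j}Q([\omega_i,\mu_j],[\omega_j,\mu_i])=\sum_{a,b}Q([\xi_a,\xi_b],[\xi_b,\xi_a])=-\frac d2 .
\]
This proves the first formula. Again by \eqref{eq:equiv} we have $\langle\mu,\omega\rangle=d$, hence $V=|\mu|^2-2\tau d+\tau^2|\omega|^2$. Now \eqref{eq:evolution} follows from the first formula and \eqref{eq:bochner}.
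\end{proof}

\begin{remark}\label{rem:awesome}
Suppose that $G$ is transitive and that $g(t)$ is awesome for the Cartan decomposition $u_t(x)$. If $l_\alpha$ and $p_a$ are the eigenvalues of $g(t)$ with respect to $Q$ on $\fk$ and on $\fp$, then
\[
V=\sum_\alpha l_\alpha+\sum_a\frac{(p_a-\tau)^2}{p_a}.
\]
So $V$ combines the quantities estimated in \cite[Section 4]{ara2}. For a general metric it also measures the failure of $\fp^*$ to be orthogonal to the fibers of $u$.
\end{remark}

\section{Algebraic bounds}\label{section:3}

In this section $g$ is any $G$-invariant metric and $u\colon M\to\Sigma$ is any smooth $G$-equivariant map. We estimate the right-hand side of \eqref{eq:evolution} for $\tau=1$, namely
\[
\cD\coloneqq|A|^2+|\nabla\omega|^2+\sum_{i,j}|[\omega_i,\omega_j]|^2-|\omega|^2,\qquad\text{in terms of}\qquad\Psi\coloneqq|\mu-\omega|^2 .
\]
The case of general $\tau$ will follow by scaling.

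Fix $x\in M$. Since $\omega\colon T_xM\to\fp$ is onto, there are orthonormal bases $e_1,\dots,e_n$ of $T_xM$ and $\xi_1,\dots,\xi_d$ of $\fp$, and numbers $s_a>0$, such that
\[
\omega_a=s_a\xi_a\quad(a\leq d),\qquad\omega_i=0\quad(i>d).
\]
The indices $a,b$ will always run from $1$ to $d$. By \eqref{eq:equiv} we have $\mu_a=s_a^{-1}\xi_a$, so
\begin{equation}\label{eq:psi}
\Psi=\sum_a(s_a^{-1}-s_a)^2+\sum_{i>d}|\mu_i|^2 .
\end{equation}
Choose an orthonormal basis $\{X_\alpha\}$ of $\fk$ such that the vectors $X_\alpha^*(x)$ are pairwise orthogonal. They lie in $\ker\omega$. Write
\[
X_\alpha^*(x)=\sqrt{l_\alpha}\,f_\alpha,\qquad\xi_a^*(x)=e_a+r_a,
\]
where $f_\alpha$ is a unit vector if $l_\alpha>0$, and $f_\alpha=0$ if $l_\alpha=0$. We have $\sum_\alpha l_\alpha=\sum_{i>d}|\mu_i^{\fk}|^2$ and $\sum_a|r_a|^2=\sum_a(s_a^{-1}-1)^2+\sum_{i>d}|\mu_i^{\fp}|^2$. Since $1$ lies between $s_a$ and $s_a^{-1}$, equation \eqref{eq:psi} yields
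\begin{equation}\label{eq:small}
\sum_\alpha l_\alpha+\sum_a|r_a|^2\leq\Psi .
\end{equation}
Finally, let
\[
c_{ab}^\alpha\coloneqq Q([\xi_a,\xi_b],X_\alpha)=-Q([X_\alpha,\xi_a],\xi_b),\qquad L\coloneqq\sum_{a,b,\alpha}(c_{ab}^\alpha)^2\,l_\alpha .
\]
From \eqref{eq:half}, from $\sum_{a,b}(c_{ab}^\alpha)^2\leq|\ad X_\alpha|^2=1$ and from \eqref{eq:small} we get
\begin{equation}\label{eq:sums}
\sum_{a,\alpha}(c_{ab}^\alpha)^2=\tfrac12\quad\text{for each }b,\qquad L\leq\Psi .
\end{equation}

We will estimate three disjoint groups of components of $A$:
\begin{equation}\label{eq:groups}
|A|^2\ \geq\ \sum_{a,b}|A_{ab}^{\fk}|^2+|A^{\fp}|^2+\sum_{i,j>d}|A_{ij}^{\fk}|^2 .
\end{equation}
The first group absorbs the negative term of $\cD$, up to an error which depends only on the lengths of the Killing fields from $\fk$.

\begin{lemma}\label{lem:first}
We have
\[
\sum_{a,b}|A_{ab}^{\fk}|^2+|\nabla\omega|^2+\sum_{i,j}|[\omega_i,\omega_j]|^2-|\omega|^2\ \geq\ -\frac L2 .
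\]
\end{lemma}

\begin{proof}
Fix $a,b,\alpha$ and abbreviate $c=c_{ab}^\alpha$, $l=l_\alpha$ and
\[
z=g(\nabla_{e_a}X_\alpha^*,e_b),\qquad P=Q(A_{ab},X_\alpha),\qquad N=Q(\nabla\omega(e_a,f_\alpha),\xi_b).
\]
The definition of $A$ and equation \eqref{eq:equiv2} read
\[
P=z+c\Big(\frac{s_a}{s_b}+\frac{s_b}{s_a}\Big),\qquad\sqrt l\,N=-s_ac-s_bz .
\]
The second identity also holds when $l=0$. Eliminating $z$ gives
\[
s_bP+\sqrt l\,N=c\,\frac{s_b^2}{s_a}.
\]
Adding the inequalities $P^2\geq2cs_bP-c^2s_b^2$ and $2N^2\geq2c\sqrt l\,N-\frac12c^2l$, we obtain
\begin{equation}\label{eq:key}
P^2+2N^2\ \geq\ c^2s_b^2\Big(\frac2{s_a}-1\Big)-\frac12c^2l .
\end{equation}

We now sum over $a,b,\alpha$. Clearly $\sum P^2=\sum_{a,b}|A_{ab}^{\fk}|^2$. The tensor $\nabla\omega$ is symmetric, and the $e_a$ together with the non-zero $f_\alpha$ are orthonormal, so $2\sum N^2\leq|\nabla\omega|^2$. Moreover $\sum_{i,j}|[\omega_i,\omega_j]|^2=\sum c^2s_a^2s_b^2$, and $|\omega|^2=2\sum c^2s_b^2$ by \eqref{eq:sums}. By \eqref{eq:key}, the left-hand side in the statement is therefore at least
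\[
\sum_{a,b,\alpha}(c_{ab}^\alpha)^2s_b^2\Big(\frac2{s_a}+s_a^2-3\Big)-\frac L2 .
\]
The lemma follows because $2/s+s^2-3=(s-1)^2(s+2)/s\geq0$ for all $s>0$.
\end{proof}

The second group recovers a part of this error, and almost all of it when $\Psi$ is small.

\begin{lemma}\label{lem:second}
We have
\[
|A^{\fp}|^2\ \geq\ \frac{L}{2\,(1+\sqrt{2\Psi})^2}.
\]
\end{lemma}

\begin{proof}
For $\xi,\eta\in\fp$ and $v\in\ker\omega$, the definition of $A$ and \eqref{eq:equiv} give
\[
Q(A(\xi^*,v),\eta)=g(\nabla_{\xi^*}\eta^*,v)+g([\xi,\eta]^*,v).
\]
Since $\nabla_{\xi^*}\eta^*-\nabla_{\eta^*}\xi^*=-[\xi,\eta]^*$, it follows that
\[
Q(A(\xi^*,v),\eta)-Q(A(\eta^*,v),\xi)=g([\xi,\eta]^*,v).
\]
For $\xi=\xi_a$, $\eta=\xi_b$ and $v=f_\alpha$, the right-hand side is $c_{ab}^\alpha\sqrt{l_\alpha}$. Squaring and summing, we get
\[
L\leq4\sum_{a,\alpha}|A^{\fp}(\xi_a^*,f_\alpha)|^2 .
\]
Now insert $\xi_a^*=e_a+r_a$. Since $A$ is skew-symmetric, $\sum_{a,\alpha}|A^{\fp}(e_a,f_\alpha)|^2\leq\frac12|A^{\fp}|^2$. By the Cauchy--Schwarz inequality and \eqref{eq:small}, $\sum_{a,\alpha}|A^{\fp}(r_a,f_\alpha)|^2\leq\Psi|A^{\fp}|^2$. The triangle inequality then gives $L\leq4(1/\sqrt2+\sqrt\Psi)^2|A^{\fp}|^2$, which is the claim.
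\end{proof}

The third group detects the non-abelian part of $\fk$. Fix $\kappa>0$, depending only on $\fg$, such that $|\ad X|_{[\fk,\fk]}|^2\geq\kappa|X|^2$ for all $X\in[\fk,\fk]$. This is possible because $[\fk,\fk]$ has trivial center and all Cartan decompositions are conjugate.

\begin{lemma}\label{lem:third}
If $[\fk,\fk]\not\subset\fg_x$, then $\sum_{i,j>d}|A_{ij}^{\fk}|^2\geq\kappa/4$.
\end{lemma}

\begin{proof}
Let $\{W_\beta\}$ be an orthonormal basis of $[\fk,\fk]$, and put
\[
m\coloneqq\sum_\beta|W_\beta^*(x)|^2>0,\qquad z_\beta\coloneqq\Big(\sum_{i,j>d}g(\nabla_{e_i}W_\beta^*,e_j)^2\Big)^{1/2}.
\]
We have $A_{ij}=Z_{ij}$ for $i,j>d$, so it suffices to show $\sum_\beta z_\beta^2\geq\kappa/4$. At $x$, the vectors $W_\beta^*$, $W_\gamma^*$ and $[W_\beta,W_\gamma]^*=\nabla_{W_\gamma^*}W_\beta^*-\nabla_{W_\beta^*}W_\gamma^*$ all lie in $\ker\omega$. Hence $|[W_\beta,W_\gamma]^*|\leq z_\beta|W_\gamma^*|+z_\gamma|W_\beta^*|$, and
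\[
\sum_{\beta,\gamma}|[W_\beta,W_\gamma]^*|^2\leq4m\sum_\beta z_\beta^2 .
\]
On the other hand, let $\mu_i'$ be the orthogonal projection of $\mu_i$ to $[\fk,\fk]$. Then
\[
\sum_{\beta,\gamma}|[W_\beta,W_\gamma]^*|^2=\sum_{i,\beta,\gamma}Q([\mu_i',W_\beta],W_\gamma)^2\geq\kappa\sum_i|\mu_i'|^2=\kappa m .\qedhere
\]
\end{proof}

We can now state the main estimate. Set $\delta\coloneqq0$ if the action is toral, and $\delta\coloneqq\kappa/2$ otherwise.

\begin{proposition}\label{prop:main}
For every $G$-invariant metric and every smooth $G$-equivariant map $u\colon M\to\Sigma$ we have, at all points of $M$,
\begin{equation}\label{eq:main}
2\cD\ \geq\ \delta-\Psi\Big(1-\frac1{(1+\sqrt{2\Psi})^2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:groups} and Lemmas \ref{lem:first} and \ref{lem:second},
\[
2\cD\ \geq\ 2\sum_{i,j>d}|A_{ij}^{\fk}|^2-L\Big(1-\frac1{(1+\sqrt{2\Psi})^2}\Big).
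\]
Since $L\leq\Psi$, this settles the toral case. Otherwise Lemmas \ref{lem:third} and \ref{lem:fibers} give \eqref{eq:main} on a dense subset of $M$, and both sides of \eqref{eq:main} are continuous.
\end{proof}

\section{The Dynamical Alekseevskii Conjecture without homogeneity}\label{section:4}

The coefficient of $\Psi$ in \eqref{eq:main} is always smaller than $1$, and it tends to $0$ with $\Psi$. The first property makes $V$ grow sublinearly, and the second then keeps $V$ bounded. Both steps are contained in a single monotonicity formula.

\begin{theorem}\label{thm:monotone}
Let $(M,g_0,G)$ be admissible, and let $g(t)$ and $u_t$, $t\in[0,T)$, be as in Section \ref{section:2}. Put $v(t)\coloneqq\max_MV(\cdot,t)$ and
\[
\cW(t)\coloneqq v(t)\,\exp\left(4\sqrt{\frac{2v(t)}{t+1}}+\frac{2v(t)}{t+1}\right).
\]
Then $\cW(t)+\delta t$ is non-increasing. In particular $V\leq\cW(0)$ on $M\times[0,T)$, and if the action is not toral, then
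\[
T\leq\frac2\kappa\,\cW(0).
\]
\end{theorem}

\begin{proof}
Replace $g(t)$ by $\tau^{-1}g(t)$. In orthonormal frames this multiplies $\omega_i$ by $\tau^{1/2}$, $\mu_i$ by $\tau^{-1/2}$ and $\nabla\omega(e_i,e_j)$ by $\tau$, and it leaves $A_{ij}$ unchanged. By Lemma \ref{lem:evolution}, the quantities of Section \ref{section:3} for the pair $(\tau^{-1}g(t),u_t)$ are therefore $\Psi=V/\tau$ and $2\cD=\Box V$. Proposition \ref{prop:main} becomes
\begin{equation}\label{eq:pde}
(\partial_t-\Delta)V\ \leq\ \frac V\tau\Big(1-\frac1{(1+\sqrt{2V/\tau})^2}\Big)-\delta .
\end{equation}

The function $V$ is smooth and $\hat G$-invariant, so its maximum is attained in a fixed compact set. Hence $v$ is locally Lipschitz, and for almost every $t$ we have $v'(t)=\partial_tV(x,t)$ at any maximum point $x$. At such a point $\Delta V\leq0$. Writing $y=\sqrt{2v/\tau}$, we deduce from \eqref{eq:pde} that
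\begin{equation}\label{eq:ode}
v'\leq\frac v\tau\cdot\frac{2y+y^2}{(1+y)^2}-\delta\qquad\text{almost everywhere.}
\end{equation}
The function $(v,\tau)\mapsto ve^{4y+y^2}$ is of class $C^1$ on $[0,\infty)\times[1,\infty)$. The chain rule and \eqref{eq:ode} give
\[
\cW'=e^{4y+y^2}\Big((1+y)^2v'-\frac v\tau(2y+y^2)\Big)\leq-\delta(1+y)^2e^{4y+y^2}\leq-\delta
\]
almost everywhere. Since $\cW$ is locally Lipschitz, $\cW(t)+\delta t$ is non-increasing. The remaining claims follow from $0\leq v\leq\cW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:fibers} the action is not toral. Hence $T<\infty$ by Theorem \ref{thm:monotone}.
\end{proof}

\begin{remark}
The initial map $u_0$ can be any smooth $\hat G$-equivariant map, and $V(\cdot,0)$ contains no derivative of $g_0$. So for each $\Lambda\geq1$ there is one bound for the singular times of all $\hat G$-invariant metrics between $\Lambda^{-1}g_0$ and $\Lambda g_0$, whatever their curvature.
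\end{remark}

\begin{remark}
A negative Einstein metric generates an immortal Ricci flow. Theorem \ref{thm:A} thus gives a short proof that a negative Einstein manifold with a transitive semisimple group of isometries is covered by $\R^n$, a result due to B\"ohm and Lafuente \cite{bl23}.
\end{remark}

\section{Convergence results}\label{section:5}

We keep the maps $u_t$ from Lemma \ref{lem:flow}. Let $F_t=u_t^{-1}(o)$, and let $\Phi_t\colon\Sigma\times F_t\to M$ be the diffeomorphism of Lemma \ref{lem:fibers}.

\subsection{The Finite-Time Case}

Let $(M_\infty,g_\infty,f)$ be a complete gradient shrinking soliton, so that $\ric+\Hess f=\frac12g_\infty$. Its self-similar flow is $g_\infty(s)=-s\,\varphi_s^*g_\infty$, $s<0$, where $\varphi_s$ is generated by $-s^{-1}\nabla f$ and $\varphi_{-1}=\mathrm{id}$. Such flows arise as blow-up limits at Type I singularities \cite{nab,emt}.

We use two known facts about the measure $dm=e^{-f}d\mathrm{vol}$. By Cao and Zhou \cite{caozhou}, $f$ grows quadratically and the volume grows at most polynomially, so Lipschitz functions belong to $H^1(m)$. By Cheng and Zhou \cite{chengzhou}, the operator $-\Delta_f=-\Delta+\nabla_{\nabla f}$ has discrete spectrum on $L^2(m)$, its non-zero eigenvalues are at least $\frac12$, and eigenfunctions with eigenvalue $\frac12$ have vanishing Hessian.

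\begin{lemma}\label{lem:liouville}
Let $w$ solve the heat equation on $(M_\infty,g_\infty(s))$, $s\in(-\infty,0)$, with uniformly bounded gradient. Then $\Hess w=0$.
\end{lemma}

\begin{proof}
Put $r=-\log(-s)$ and $\tilde w(\cdot,r)=(-s)^{-1/2}\,w(\varphi_s^{-1}(\cdot),s)$. Then $\partial_r\tilde w=\Delta_f\tilde w+\frac12\tilde w$ on the fixed manifold $(M_\infty,g_\infty)$, and $|\nabla\tilde w|$ is bounded uniformly in $r\in\R$. By completeness, compactly supported functions are dense in $H^1(m)$, so we may test the equation against a normalized eigenfunction $\psi$ with eigenvalue $\lambda$. The coefficient $c(r)=\int\tilde w\psi\,dm$ satisfies $c(r)=c(0)e^{(1/2-\lambda)r}$, while $\lambda c(r)^2\leq\int|\nabla\tilde w|^2dm$ stays bounded. Letting $r\to-\infty$ shows that $c=0$ whenever $\lambda>\frac12$. Hence $\tilde w(\cdot,r)$ lies in the sum of the eigenspaces for $0$ and $\frac12$.
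\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:flow}, $|\omega|$ is bounded on $M\times[0,T)$. By Lemma \ref{lem:evolution} and the maximum principle, $|\mu|^2\leq\max_M|\mu|^2(\cdot,0)+2dT$. Since $|\omega_a|=s_a$ and $|\mu_a|=s_a^{-1}$, the singular values $s_1,\dots,s_d$ of $du_t$ stay in a fixed compact interval $J\subset(0,\infty)$.

The maps $u^j_s\coloneqq u_{T+s/\lambda_j}$ solve the harmonic map heat flow from $(M,\lambda_jg(T+s/\lambda_j))$ to $(\Sigma,\lambda_jB)$, and their singular values lie in $J$ as well. Let $y_j=u^j_{-1}(x_j)$. In normal coordinates at $y_j$, the targets converge smoothly to $\E^d$. The bound on $du^j$ and interior estimates control all derivatives of $u^j$ on compact subsets of the limit space-time. Hence a subsequence converges smoothly to a solution
\[
w\colon M_\infty\times(-\infty,0)\to\E^d
\]
of the heat equation whose differential has its $d$ singular values in $J$.

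By Lemma \ref{lem:liouville} the gradients of the components of $w(\cdot,-1)$ are parallel, and they are linearly independent. Their flows split $(M_\infty,g_\infty)$ isometrically as $E_\infty\times\E^d$, where $E_\infty$ is the zero set of $w(\cdot,-1)$. The soliton equation restricts to this factor. By the implicit function theorem, the fibers of $u^j_{-1}$ through $x_j$ converge to $E_\infty$ in the pointed smooth topology. Finally, an element of $G$ maps the fiber through $x_j$ isometrically onto $F_{t_j}$.
\end{proof}

\subsection{The Immortal Case}

Here we use that Theorem \ref{thm:monotone} bounds $V$ independently of time.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:monotone} the action is toral, so $[K,K]$ acts trivially on $F_t$. A compact simple ideal of $\fg$ would lie in $[\fk_y,\fk_y]$ for every $y\in\Sigma$. It would then act trivially on $M$, which is impossible for a subalgebra of the isometry algebra.

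Fix $t$, and measure lengths on $M$ and on $F_t$ with the metric $\tau^{-1}g(t)$. For this metric Theorem \ref{thm:monotone} gives
\[
\Psi\leq\varepsilon^2,\qquad\varepsilon\coloneqq\sqrt{\cW(0)/\tau}.
\]
Consider a tangent vector of $\Sigma\times F_t$ at $(\exp(Y)\cdot o,x)$, given by a variation $\dot Y\in\fp_o$ of $Y$ and a vector $w\in T_xF_t=\ker\omega$. The left-translated differential of the exponential map of $G$ is
\[
\frac{1-e^{-\ad Y}}{\ad Y}\dot Y=\xi+X,\qquad\xi=\frac{\sinh(\ad Y)}{\ad Y}\dot Y\in\fp_o,\qquad X=-\tanh\Big(\frac{\ad Y}2\Big)\xi\in\fk_o .
\]
As $\ad Y$ is symmetric, $|X|\leq|\xi|$ for every $Y$. In the product metric $B\oplus\tau^{-1}g(t)|_{F_t}$ our tangent vector has length $\ell=(|\xi|^2+|w|^2)^{1/2}$. Its image under $d\Phi_t$, moved back to $x$ by the isometry $\exp(-Y)$, is $\xi^*+X^*+w$. In the notation of Section \ref{section:3}, with $\xi=\sum_aq_a\xi_a$,
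\[
\xi^*+X^*+w=\Big(\sum_aq_ae_a+w\Big)+\Big(\sum_aq_ar_a+X^*\Big).
\]
The first bracket has length $\ell$. By \eqref{eq:small}, the second has length at most $\varepsilon|\xi|+\varepsilon|X|\leq2\varepsilon\ell$. So $d\Phi_t$ changes all lengths by a factor between $1-2\varepsilon$ and $1+2\varepsilon$. Multiplying both metrics by $\tau$, and using $\tau/t=1+1/t$, we obtain the stated inequalities with a constant $C$ depending only on $\cW(0)$.

In particular, the bi-Lipschitz distortion between $(M,t^{-1}g(t))$ and $(\Sigma,B)\times(F_t,t^{-1}g(t))$ tends to $1$. Suppose that the former spaces converge in the pointed Gromov--Hausdorff sense along $t_j\to\infty$. Then the products have the same limit. The second factors embed isometrically in the products, so they subconverge as well. Since $\Sigma$ is homogeneous, the limit is the product of $(\Sigma,B)$ with the limit of these factors.
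\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The Lie algebra of Killing fields of $\tilde N$ has finitely many simple ideals, and the deck group permutes them. A subgroup of finite index therefore normalizes $\fg$, and it still acts cocompactly on $\tilde N$. Thus $(\tilde N,g(0),G)$ is admissible, where $G$ is the connected group generated by $\fg$. The lifted flow is immortal, so Theorems \ref{thm:A} and \ref{thm:C} apply.
\end{proof}

\begin{remark}
Suppose that $G$ is transitive and $M$ is simply connected. Then $F_t$ is a simply connected orbit of $K$ on which $[K,K]$ acts trivially, so it is a flat Euclidean space. In this case Theorem \ref{thm:C} shows that $(M,t^{-1}g(t))$ tends to $\Sigma\times\E^{n-d}$ in the global bi-Lipschitz sense. This is the limit found by Lott \cite{lot07} for the universal cover of $SL(2,\R)$, and by Araujo \cite{ara2} for awesome metrics.
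\end{remark}

\begin{remark}
The function $V$ need not tend to zero. On the universal cover of $SL(2,\R)$, take the left-invariant metrics $l\,Q|_{\fk\times\fk}+p\,Q|_{\fp\times\fp}$, and let $u_t$ be the projection to $G/K$, which is harmonic. The Ricci flow is
\[
p'=1+\frac l{2p},\qquad l'=-\frac{l^2}{2p^2}.
\]
Thus $(1/l)'=1/(2p^2)$ is integrable, and $l$ has a positive limit. For these maps $\Phi_t$ the error in Theorem \ref{thm:C} is exactly of order $t^{-1/2}$.
\end{remark}

\end{document}
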